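\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\env}{\mathcal{E}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\KL}{\mathrm{KL}}

\title{Uniqueness of the Gibbs measure with given slope\\ in the disordered six-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the six-vertex model on the square lattice with arbitrary periodic weights satisfying $-1<\Delta<1$ at every vertex. We prove that every interior slope carries exactly one ergodic Gibbs measure, that this measure has trivial tail, and that the surface tension is strictly convex. The proof uses neither monotonicity nor integrability. It couples two Gibbs measures in a random environment in which their difference can be exchanged strand by strand.
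\end{abstract}

\section{Introduction}

An {\em ice configuration} is an orientation of the edges of $\Z^2$ with two incoming edges at every vertex. In the {\em six-vertex model} a vertex $v$ has a positive weight $w_v(S)$ for each of the six possible sets $S$ of incoming edges. We call the three numbers $\sqrt{w_v(S)w_v(S^c)}$ the {\em sides} of $w_v$. The weight is {\em disordered} if its sides satisfy the strict triangle inequalities. If the sides are denoted by $\mathbf a,\mathbf b,\mathbf c$ as usual, this means that $\Delta=(\mathbf a^2+\mathbf b^2-\mathbf c^2)/2\mathbf{ab}$ lies in $(-1,1)$.

An ice configuration is the gradient of a height function, so an ergodic Gibbs measure has a {\em slope} in $[-1,1]^2$. Sheffield (2005, \cite{She}) showed that for planar height functions with convex nearest-neighbor interactions an interior slope determines the measure. His theorem covers square ice and the dimer point $\Delta=0$, where Kenyon, Okounkov and Sheffield (2006, \cite{KOS}) described all these measures. The same classification has long been expected in the whole disordered regime. (See for example \cite{PR}, or the introduction of \cite{Agg}.)

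Much of the later progress uses the FKG property, which requires $\mathbf c\ge\max(\mathbf a,\mathbf b)$. Under this condition Lammers and Tassy (2020, \cite{LT}) proved that the surface tension is strictly convex, and they asked how monotonicity can be relaxed. In the monotone part of the disordered regime, uniqueness at slope zero has been deduced from delocalization; see Ryan (2026, \cite{Ryan}). Gaussian fluctuations are known for particular states, namely at slope zero with $\mathbf a=\mathbf b$ \cite{DKLM,OAI} and for small perturbations of dimers \cite{GMT}. These results do not give the classification for general slopes and weights.

We settle the question for all disordered weights. The weights may vary periodically, so the model need not be integrable.

\begin{theorem}\label{th:main}
Let the weights $w_v$ be disordered and periodic under $\Gamma=L\Z^2$. For every $s\in(-1,1)^2$ there is exactly one $\Gamma$-ergodic Gibbs measure of slope $s$, and it has trivial tail. The surface tension is strictly convex on $(-1,1)^2$.
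\end{theorem}

\noindent The statement fails on both sides of the disordered regime. For $\Delta>1$ some slopes carry no ergodic Gibbs measure (Aggarwal, \cite{Agg}). For $\Delta<-1$ and $L=2$ the slope zero carries at least two (Glazman and Peled, \cite{GP}). We do not treat $|\Delta|=1$.

\section{Basic definitions and preliminaries}

The weights $w$ are fixed as in Theorem~\ref{th:main}. The words {\em invariant} and {\em ergodic} refer to $\Gamma$. The {\em edges of a box} $\Lambda\subset\Z^2$ are those with an endpoint in $\Lambda$, and the {\em boundary edges} have exactly one endpoint there. We write $\Lambda_n$ for a square box of side $n$ centered at the origin, up to rounding.

For any weights $\omega=(\omega_v)$, the weight $\wt_\omega(X)$ of an ice configuration on $\Lambda$ is the product of its vertex weights. Let $Z_\omega(\Lambda)$ be the total weight of all configurations, and $Z^\xi_\omega(\Lambda)$ that of the configurations with boundary arrows $\xi$. We only consider those $\xi$ for which the latter is positive. A probability measure on ice configurations is a {\em Gibbs measure} if, given the arrows outside a box and on its boundary, the configuration inside has probability proportional to $\wt_w$.

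The {\em height function} $h$ is defined on the faces. It increases by one when we cross an arrow pointing to our left, and decreases by one otherwise. The {\em slope} $s(\mu)$ of an invariant measure is the mean gradient of $h$. If $\mu$ is ergodic, then almost surely $h(x)=s(\mu)\cdot x+o(|x|)$, and we say that the configuration has {\em asymptotic slope} $s(\mu)$. The slope lies on a given side of the square $[-1,1]^2$ if and only if all horizontal (or all vertical) arrows almost surely have one given direction. The other slopes are {\em interior}.

For an invariant measure $\mu$ let $F(\mu)$ be the sum of its entropy and its expected log-weight, both per vertex. The maximizers of $F$ are the {\em equilibrium states}. The {\em surface tension} is $\sigma(s)=-\max\{F(\mu):s(\mu)=s\}$. We use the following classical facts (see \cite{Rue,Geo}).
\begin{enumerate}[(F1)]
\item $F$ is affine and upper semicontinuous, and $F(\mu)$ is the average of $F$ over the ergodic components of $\mu$. We have $\max F=\lim n^{-2}\log Z_w(\Lambda_n)$, and equilibrium states are Gibbs measures. If $\mu$ is an invariant Gibbs measure, then $F(\mu)=\lim n^{-2}\EE_\mu\log Z_w^\xi(\Lambda_n)$.
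\item Conditioning a Gibbs measure $\mu$ on the tail $\sigma$-field gives a random Gibbs measure $\lambda$ with trivial tail and with mean $\mu$. If $\mu$ is ergodic, then the law of $\lambda$ is invariant and ergodic. Gibbs measures with trivial tail will be called {\em phases}. Distinct phases are mutually singular, and an invariant phase is mixing.
\end{enumerate}
We also use the discrete Kirszbraun property: an integer function on a set of faces extends to a height function if it has the checkerboard parity and is $1$-Lipschitz for the $\ell^1$-distance. Indeed, $\min_y(h(y)+|x-y|)$ is an extension.

\begin{lemma}\label{lm:flex}
Let $X$ have an interior asymptotic slope. Then any ice configuration on a box can be created by changing finitely many arrows of $X$. Furthermore $X$ is a strongly connected digraph.
\end{lemma}
\begin{proof}
For the first statement apply the Kirszbraun property to the given box and the outside of a much larger one. Assume next that the set $S$ of vertices reachable from some vertex is not all of $\Z^2$. Then every edge between $S$ and its complement points into $S$. Walk on the faces along the boundary of $S$, keeping $S$ on the left. After $k$ steps the height has increased by $k$, which is impossible for large $k$.
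\end{proof}

What we actually prove is the following statement.

\begin{theorem}\label{th:eq}
Let $\mu$ and $\nu$ be ergodic equilibrium states whose slopes do not lie on a common side of $[-1,1]^2$. Then $\mu=\nu$, and this measure has trivial tail.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:main} from Theorem~\ref{th:eq}]
Let $s$ be interior and let $u$ be any subgradient of the convex function $\sigma$ at $s$. Multiply $w_v(S)$ by $e^{u\cdot g(S)}$, where $g(S)=-g(S^c)$ is the average gradient of $h$ around $v$. This changes neither the sides nor the Gibbs measures, and it adds $u\cdot s(\mu)$ to $F(\mu)$. For the new weights some equilibrium state $\nu$ has slope $s$.

Almost all ergodic components of $\nu$ are equilibrium states. Suppose that none of these has interior slope. By Theorem~\ref{th:eq} any two of their slopes lie on a common side. Then all of them lie on one side, and so does $s$, a contradiction. Hence some ergodic equilibrium state has interior slope, and by Theorem~\ref{th:eq} there is no other equilibrium state. So $\nu$ is ergodic and has trivial tail. Moreover the supporting plane touches $\sigma$ only at $s$, which gives strict convexity.

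Let $\mu$ be any ergodic Gibbs measure of slope $s$. Sample boundary arrows $\xi$ of $\Lambda_n$ from $\mu$, and boundary arrows $\eta$ of $\Lambda_{(1-\varepsilon)n}$ from $\nu$. Both boundary height functions are within $o(n)$ of $s\cdot x$. By the Kirszbraun property the annulus between them can be filled, with probability tending to one. In that case
$$Z_w^\xi(\Lambda_n)\ge e^{-O(\varepsilon n^2)}Z_w^\eta(\Lambda_{(1-\varepsilon)n}).$$
By (F1) we get $F(\mu)\ge F(\nu)$, therefore $\mu=\nu$.
\end{proof}

\section{The localization method}

A positive vertex weight is {\em acute} if its sides form an acute triangle. In this section we write disordered weights as mixtures of acute ones while keeping one linear constraint. The procedure is analogous to the localization lemma of Lov\'asz and Simonovits (1993, \cite{LS93}).

\begin{lemma}\label{lm:ellipse}
For every disordered weight $w_v$ there is a compact set $K_v$ of acute weights with the following property. For every linear functional $\varphi$, the weight $w_v$ is a convex combination of two elements $\omega',\omega''\in K_v$ with $\varphi(\omega')=\varphi(\omega'')=\varphi(w_v)$.
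\end{lemma}
\begin{proof}
If $w_v$ is acute, take $K_v=\{w_v\}$. Otherwise number the sides so that $\ell_2^2+\ell_3^2\le \ell_1^2<(\ell_2+\ell_3)^2$. We define a weight $w^{x,y}$ which is an affine function of $(x,y)$. Multiply the two values belonging to $\ell_1$ by $1+y$ and by $1-y$. Multiply both values belonging to $\ell_2$ by $1+x/\ell_2$, and both values belonging to $\ell_3$ by $1-x/\ell_3$. The new sides are $\ell_1\sqrt{1-y^2}$, $\ell_2+x$ and $\ell_3-x$. For $\rho\ge\ell_1$ consider the ellipse
$$\ell_1^2y^2+(\ell_2+x)^2+(\ell_3-x)^2=\rho^2 .$$
Let first $\rho=\ell_1$. Then $\ell_2+x$ and $\ell_3-x$ are at most $\ell_1$ and their sum exceeds $\ell_1$, so both are positive. Hence $|y|<1$, and the new sides form a non-degenerate right triangle whose hypotenuse is the first side. By compactness, for $\rho$ slightly larger than $\ell_1$ all weights on the ellipse are positive and acute. Let $K_v$ be this set of weights.

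The origin lies strictly inside this ellipse. The affine function $\varphi(w^{x,y})$ is constant on some line through the origin, and this line meets the ellipse in the two required points.
\end{proof}

Put $K=\bigcup_v K_v$, a finite union by periodicity. A function of $(\omega_v)_{v\in\Lambda}$ is {\em multilinear} if it is linear in each $\omega_v$. All partition functions are of this kind.

\begin{lemma}\label{lm:loc}
For every multilinear $\Phi$ there is a finitely supported probability measure $m$ on $K^\Lambda$ such that
\begin{enumerate}[{\rm (i)}]
\item $\Phi(\omega)=\Phi(w)$ on the support of $m$,
\item $\int\Psi\,dm=\Psi(w)$ for every multilinear $\Psi$.
\end{enumerate}
The measure $m$ can be chosen as a measurable function of $\Phi$.
\end{lemma}
\begin{proof}
Take the vertices one by one. At $v$ apply Lemma~\ref{lm:ellipse} to $\Phi$ as a function of the weight of $v$, the other weights having their current values. Choose $\omega'$ or $\omega''$ with the probabilities given by the convex combination. Then $\Phi$ never changes, and every $\Psi$ is a martingale. When the line in Lemma~\ref{lm:ellipse} is not unique we take the $x$-axis, which ensures measurability.
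\end{proof}

\begin{corollary}\label{co:transfer}
Let $A,B,C,D$ be multilinear with non-negative coefficients. If $AB\le CD$ for all acute weights, then $A(w)B(w)\le C(w)D(w)$.
\end{corollary}
\begin{proof}
We may assume $A(w)B(w)>0$. Take $\Phi=A/A(w)-B/B(w)$. Then $\sqrt{AB}$ is a constant multiple of $A$ on the support of $m$, so by the Cauchy--Schwarz inequality
\[
\sqrt{A(w)B(w)}=\int\sqrt{AB}\,dm\le\int\sqrt{CD}\,dm\le\sqrt{C(w)D(w)}.\qedhere
\]
\end{proof}

\section{The coupling $(\omega,X,Y)$}

\subsection{Strand decompositions}

We decompose the difference of two configurations by pairing edges at each vertex. Such pairings are used for switch chains by Cooper, Dyer and Greenhill \cite{CDG} and by Mikl\'os, Erd\H os and Soukup \cite{MES}. The weighted form is McQuillan's windability \cite{McQ}, and the role of acute weights in the six-vertex model goes back to Cai, Liu and Lu (2019, \cite{CLL}).

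Two ice configurations $X$ and $Y$ differ on $0$, $2$ or $4$ edges at each vertex, and half of these edges are incoming in $X$.

\begin{definition}
A {\bf triple} $T=(X,Y,\pi)$ consists of two ice configurations and, at each vertex, a matching $\pi_v$ of the differing edges in which every pair has one incoming and one outgoing edge. These matchings decompose the differing edges into trails, called {\bf strands}, which we orient as in $X$. To {\bf flip} a strand means to reverse it in both $X$ and $Y$.
\end{definition}

Let $\omega$ be acute. If $X$ and $Y$ differ on at most two edges at $v$, then the weight of $T$ at $v$ is the product of the weights of $X$ and $Y$ at $v$. Assume that they differ on all four. The three partitions of these edges into two pairs correspond to the three sides $\ell_1,\ell_2,\ell_3$ of $\omega_v$. If $\pi_v$ is the $j$th partition, then the weight of $T$ at $v$ is
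$$t_j=(\ell_1^2+\ell_2^2+\ell_3^2)/2-\ell_j^2>0 .$$
Let $\wt_\omega(T)$ be the product over the vertices.

\begin{lemma}\label{lm:strand}
We have $\sum_\pi\wt_\omega(X,Y,\pi)=\wt_\omega(X)\wt_\omega(Y)$, and flips do not change $\wt_\omega(T)$.
\end{lemma}
\begin{proof}
Suppose that all four edges at $v$ differ, and that the $i$th partition separates the incoming edges from the outgoing ones. Then $\pi_v$ is one of the other two partitions, and their weights add up to $\ell_i^2$. A flip keeps $\pi_v$. At a vertex with two differing edges a flip just exchanges the local states of $X$ and $Y$.
\end{proof}

\subsection{Construction}

From now on $\mu$ and $\nu$ are as in Theorem~\ref{th:eq}. Let $(\lambda,\lambda')$ be any random pair of Gibbs measures with invariant law and with means $\mu$ and $\nu$. For a box $\Lambda$ we denote the boundary arrows of $X$ and $Y$ by $\xi$ and $\eta$.

\begin{lemma}\label{lm:coupling}
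There is an invariant joint law $\PP$ of $(\lambda,\lambda')$, weights $\omega\in K^{\Z^2}$ and a triple $T=(X,Y,\pi)$ with the following properties, where $\env=(\lambda,\lambda',\omega)$.
\begin{enumerate}[{\rm (i)}]
\item $T$ is a {\bf Gibbs triple}: given $\env$ and given $T$ outside a box and on its boundary, the triple inside has probability proportional to $\wt_\omega$.
\item For every box $\Lambda$, all boundary arrows $\xi_0$ and every multilinear function $\Psi$ of the weights in $\Lambda$,
$$\EE\Big[\frac{\Psi(\omega)}{Z^{\xi_0}_\omega(\Lambda)}\,\mathbf 1_{\xi=\xi_0}\ \Big|\ \lambda,\lambda'\Big]=\frac{\Psi(w)}{Z_w^{\xi_0}(\Lambda)}\,\lambda(\xi_0),$$
and the same holds with $\eta$ and $\lambda'$. In particular, given $(\lambda,\lambda')$, the laws of $X$ and $Y$ are $\lambda$ and $\lambda'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $(\lambda,\lambda')$ and work first in $\Lambda_n$. Put $M(\omega)=\sum_\xi\lambda(\xi)Z^\xi_\omega/Z_w^\xi$, and define $M'$ in the same way from $\lambda'$. Both are equal to $1$ at $w$. Take the measure $m$ of Lemma~\ref{lm:loc} for $\Phi=M-M'$, and give $(\omega,T)$ the probability
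$$\frac{m(\omega)}{M(\omega)}\cdot\frac{\lambda(\xi)}{Z_w^\xi}\cdot\frac{\lambda'(\eta)}{Z_w^\eta}\cdot\wt_\omega(T).$$
Property (i) clearly holds inside $\Lambda_n$. Since $M=M'$ on the support of $m$, the marginal of $(\omega,X)$ is $m(\omega)\lambda(\xi)\wt_\omega(X)/Z_w^\xi$, and similarly for $Y$. In particular the total mass is $1$.

To compute the left side of (ii), sum first over the arrows inside $\Lambda$. This cancels the denominator $Z_\omega^{\xi_0}(\Lambda)$, and what remains is the $m$-integral of a multilinear function. So $\omega$ may be replaced by $w$, and (ii) follows because $\lambda$ is a Gibbs measure.

Now extend $\omega$ and $T$ arbitrarily outside $\Lambda_n$, translate everything by a uniform element of $\Gamma\cap\Lambda_n$, and take a subsequential weak limit. The limit is invariant. Properties (i) and (ii) pass to it, since $K$ is compact and the functions in them are continuous. The last statement is the case $\Psi=\wt_\omega(X_0)$, for a fixed configuration $X_0$.
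\end{proof}

For $0\le p\le1$ let $T^p=(X^p,Y^p,\pi)$ be obtained from $T$ by flipping each {\em infinite} strand independently with probability $p$. The next lemma follows the strategy of Sheffield \cite{She}: an operation which preserves the optimal free energy must preserve the Gibbs property.

\begin{lemma}\label{lm:hybrid}
Every $T^p$ is a Gibbs triple. Furthermore $(\env,X^1,Y^1)$ has the same law as $(\env,Y,X)$.
\end{lemma}
\begin{proof}
Let $R_n(p)$ be the expected relative entropy of the law of $T^p$ on $\Lambda_n$, given $\env$, with respect to the probability measure $\wt_\omega/Z_\omega(\Lambda_n)^2$ on triples. The triples $T$ and $T^p$ have the same weight. On $\Lambda_n$ the triple $T$ is determined by $T^p$ and the set of flipped boundary edges. Hence $R_n(p)\le R_n(0)+4n\log2$. Using first (i), then (ii) with Jensen's inequality, and finally (F1), we get
$$R_n(0)\le\EE\log\frac{Z_\omega(\Lambda_n)^2}{Z_\omega^\xi(\Lambda_n)Z_\omega^\eta(\Lambda_n)}\le\EE\log\frac{Z_w(\Lambda_n)^2}{Z_w^\xi(\Lambda_n)Z_w^\eta(\Lambda_n)}=o(n^2).$$
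Fix boxes $B\subset B'$. Consider the law of $T^p$ inside $B$ given $\env$ and the rest of $B'$, and let $\kappa\ge0$ be its expected relative entropy with respect to the law required in (i). The box $\Lambda_n$ contains $cn^2$ translates of $B'$ without common edges. The chain rule and convexity give $R_n(p)\ge cn^2\kappa$. So $\kappa=0$ for every $B'$, and $T^p$ is a Gibbs triple.

By (i), flipping all closed strands inside a box preserves the law of $(\env,T)$. Letting the box grow, so does flipping all finite strands. Flipping all strands exchanges $X$ and $Y$, which proves the second statement.
\end{proof}

\section{Infinite strands -- general considerations}

Let $N$ be the number of infinite strands of $T$. The rest of the proof has three steps.
\begin{enumerate}[(Step 1)]
\item Any difference between $\lambda$ and $\lambda'$ is carried by the event $N=1$ (Key Lemma~\ref{lm:key}).
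\item An ergodic equilibrium state with interior slope consists of finitely many periodic phases (Subsection~\ref{ss:many}).
\item Two periodic phases cannot differ along a single strand (Subsection~\ref{ss:periodic}).
\end{enumerate}

\subsection{Routing a trail through a box}

\begin{lemma}\label{lm:route}
Let $\theta<1$, let $n$ be large, and let $e\ne e'$ be boundary edges of $\Lambda=[1,n]^2$. There is a directed trail $\gamma$ in $\Lambda$ from $e$ to $e'$ with the following property. Suppose that in $\xi$ the edge $e$ points inward and $e'$ points outward. Suppose also that the heights $h_\xi$ of the boundary faces are within $(1-\theta)n/20$ of an affine function with slope in $[-\theta,\theta]^2$. Then $\xi$ extends to an ice configuration containing $\gamma$.
\end{lemma}
\begin{proof}
By symmetry let $e$ be horizontal, in row $y_1$. If $e'$ is horizontal, let $\gamma$ follow the row of $e$, the middle column and the row of $e'$. (If the two rows coincide, then $\gamma$ is straight.) If $e'$ is vertical, in column $x_1$, choose $x_0\ne x_1$ and $y_0\ne y_1$ in $[n/3,2n/3]$. Then let $\gamma$ follow row $y_1$, column $x_0$, row $y_0$ and column $x_1$. In all cases $\gamma$ uses at most four lines, each in one direction.

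We first solve the problem in a rectangle $R\subset\Lambda$ with sides at most $n/4$ that touches the boundary. Cut the rows and columns of $R$ at the turns of $\gamma$, and give each piece a constant direction. A piece is constrained both by $\xi$ and by $\gamma$ only if it contains $e$ or $e'$, and then the two constraints agree. If $R$ contains a turn, then $R$ touches only one side of $\Lambda$. One of the four pieces at the turn is then parallel to this side and is not used by $\gamma$. We orient this piece so that the ice rule holds at the turn. At the other vertices the rule holds automatically.

Now we treat the whole box. Let the {\em cost} of a step between adjacent faces be the prescribed height increment if the step crosses $\gamma$, and $1$ otherwise. We claim that every path of faces from a boundary face $p$ to a boundary face $q$ costs at least $h_\xi(q)-h_\xi(p)$. Let $k$ be the $\ell^1$-diameter of the path. If $k<n/5$, the claim follows from the solution in a rectangle $R$. Let $k\ge n/5$. The path crosses at least $k$ different lines. Its crossings of any one line alternate in direction, so a line used by $\gamma$ contributes at least $-1$. Hence the cost is at least
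$$k-8\ \ge\ \theta k+(1-\theta)n/10\ \ge\ h_\xi(q)-h_\xi(p).$$

Define $h(q)$ as the minimum of $h_\xi(p)$ plus the cost of a path from $p$ to $q$, over all boundary faces $p$ and all paths. By the claim $h$ is finite and extends $h_\xi$. It has the checkerboard parity, and no increment exceeds the cost of the step. So it is a height function with the prescribed increments across $\gamma$.
\end{proof}

\subsection{The case that several infinite strands exist}

The next proof shows that the infinite strands cannot be told apart, in the spirit of Lyons and Schramm (1999, \cite{LS99}).

\begin{keylemma}\label{lm:key}
Let $f(X)=f(\env,X)$ be bounded and measurable, depending on $X$ only through a finite edge set $B$. Then
$$\EE\big[f(Y)-f(X)\big]=\EE\big[f(X^1)-f(X);\ N=1\big].$$
\end{keylemma}
\begin{proof}
By Lemma~\ref{lm:hybrid} the left side equals $\EE[f(X^1)-f(X)]$. So it is enough to show that the polynomial $U(p)=\EE[f(X^p);N\ge2]$ has zero derivative at each $0<p<1$.

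A {\em move} is either a change of a triple in finitely many places or the flip of one infinite strand. There are countably many moves, and each of them takes the law of $(\env,T^p)$ to an absolutely continuous one. For the first kind this is the Gibbs property, and for the second kind it follows from $0<p<1$. Therefore an almost sure property of $(\env,T^p)$ almost surely holds for all triples reachable from $T^p$ by finitely many moves.

\smallskip\noindent{\bf (a)} {\em The configurations $X^p$ and $Y^p$ have interior asymptotic slopes.}
They have asymptotic slopes by ergodic decomposition. Assume, say, that with positive probability all horizontal arrows of $X^p$ point east. On this event a strand with a horizontal edge is infinite, and it has at most one edge between any two adjacent columns. Flipping it would produce westward arrows with density zero, which is a null event for an invariant law. So no strand has a horizontal edge, and all horizontal arrows of $X$ and $Y$ point east. By ergodicity the slopes of $\mu$ and $\nu$ lie on a common side, a contradiction.

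\smallskip\noindent{\bf (b)} {\em Any incoming tail of an infinite strand can be joined to any outgoing tail by a finite change.}
Take a large box $\Lambda_n$. Let $e$ be the first edge of the incoming tail that touches it, and let $e'$ be the last such edge of the outgoing tail. By (a), Lemma~\ref{lm:route} applies to $X^p$ and to the reverse of $Y^p$. So we can change them inside the box so that the first contains $\gamma$ and the second contains its reverse. Finally we match the consecutive edges of $\gamma$.

\smallskip\noindent{\bf (c)} {\em The drift of a strand.}
For $z\in\Gamma$ and an infinite strand $P$ of $T^p$, let $\delta_P^z$ be the change caused by flipping $P$ in the translate of $f$ supported on $B+z$. For $e\in P$ put
$$\varphi(e)=\sum_{z:\ e\in B+z}\frac{\delta^z_P}{|P\cap(B+z)|}.$$
Let $\epsilon_P=-1$ if $P$ was flipped in passing from $T$ to $T^p$, and $\epsilon_P=1$ otherwise. Let $E_0$ contain one edge from each $\Gamma$-orbit. Differentiating, and using invariance, we get
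\begin{equation}\label{eq:russo}
U'(p)=\sum_{e\in E_0}\EE\big[\epsilon_P\,\varphi(e);\ N\ge2,\ e\text{ lies on an infinite strand }P\big].
\end{equation}
Passing to the next edge of a strand is an equivariant bijection. So it preserves the finite measure on rooted configurations which appears in \eqref{eq:russo}. By the ergodic theorem $\varphi$ has the same average $d(P)$ along the two tails of $P$, and we may replace $\varphi(e)$ by $d(P)$ in \eqref{eq:russo}. Flipping $P$ changes the sign of $d(P)$.

The function $\varphi$ is not local, but its average along a tail is not affected by finite changes. Indeed, choose functions $\varphi_k$ that depend on $\env$ and on $T^p$ within a finite distance from the root, with $\sum_k\|\varphi-\varphi_k\|_1<\infty$. Almost surely their averages along every tail converge to that of $\varphi$. The same then holds in all reachable triples, and the averages of $\varphi_k$ are clearly not affected.

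\smallskip\noindent{\bf (d)} {\em The drift vanishes if $N\ge2$.}
By (b) and (c), in each reachable triple all infinite strands have the same drift $d$. A finite change keeps $d$, and a flip changes its sign. Let $H_1$ and $H_2$ be the incoming and outgoing tails of a strand, and let $H_3$ be the incoming tail of another one. Flip the first strand. Join $H_3$ to $H_1$ and flip the new strand. Join $H_2$ to $H_3$ and flip the new strand. After these three flips the drift is $-d$. But each $H_i$ has been flipped twice, so the final triple is a finite change of the initial one. Hence $d=0$, and $U'(p)=0$.
\end{proof}

On the event $N=1$ we denote the infinite strand by $P$.

\begin{corollary}\label{co:key}
The measures $\mu$ and $\nu$ have the same slope, which is therefore interior. Furthermore, if the event $A$ depends on a finite edge set $B$, then some $e\in B$ satisfies
$$\PP(N=1,\ e\in P)\ \ge\ \EE|\lambda(A)-\lambda'(A)|\,/\,|B|.$$
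\end{corollary}
\begin{proof}
A unique infinite strand has positive density by invariance, so its asymptotic velocity is zero. Let $f$ be the sum of the arrows of $E_0$, viewed as vectors. By the ergodic theorem along $P$, the right side in the Key Lemma vanishes for this $f$. This is the first statement. For the second take $f=\mathrm{sign}(\lambda'(A)-\lambda(A))\,\mathbf 1_A$.
\end{proof}

\section{Infinite strands -- along a single strand}

\subsection{Sinks and sources}

To flip a part of a strand we orient the two halves of each edge separately, keeping the ice rule at the vertices. An edge is a {\em sink} if both halves point to its midpoint, and a {\em source} if both point away from it. Lemma~\ref{lm:strand} concerns one vertex at a time, so it remains valid.

Let $a$ and $b$ be edges inside a box, and let $\alpha$ be a pattern of arrows on an edge set $W$ avoiding them. Let $Z_\omega^\xi(a,b;\alpha)$ be the total weight of the configurations with boundary arrows $\xi$, pattern $\alpha$, a single sink $a$ and a single source $b$. For $a=b$ we mean ordinary configurations, and then we also write $Z^\xi_\omega(\alpha)$. Inequalities of the following type are familiar for near-perfect matchings \cite{BSVV}.

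\begin{lemma}\label{lm:compose}
We have $Z_w^\xi(a,b;\alpha)\,Z_w^\xi(b,c;\alpha)\le Z_w^\xi(a,c;\alpha)\,Z_w^\xi(\alpha)$.
\end{lemma}
\begin{proof}
By Corollary~\ref{co:transfer} we may assume that the weights are acute. We may also assume $b\ne a,c$. In a triple counted on the left, two strands start at the midpoint of $b$, and they end at the midpoints of $a$ and $c$. Flip the one ending at $a$. (If $a=c$, flip the one starting with a fixed half of $b$.) The first configuration becomes an ordinary one, and the second is counted by $Z^\xi(a,c;\alpha)$. The map preserves the weight. It is injective, because the flipped piece can be read off from the image.
\end{proof}

Let $\lambda$ be a phase whose configurations have an interior asymptotic slope. Put $r_n=Z_w^\xi(a,b;\alpha)/Z_w^\xi$, computed in $\Lambda_n$ with $\xi$ sampled from $\lambda$. For $k<n$, the variable $r_n$ is at least the conditional expectation of $r_k$ given the outside and the boundary of $\Lambda_n$. So we can define
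$$G_\lambda(a,b;\alpha)=\lim_n\EE_\lambda r_n=\sup_n\EE_\lambda r_n .$$
Since the tail is trivial, the backward martingale theorem gives $\liminf r_n\ge G_\lambda(a,b;\alpha)$ almost surely, and for $a=b$ it gives $r_n\to\lambda(\alpha)$. Lemma~\ref{lm:compose} and Fatou's lemma now imply
\begin{equation}\label{eq:G}
G_\lambda(a,b;\alpha)\,G_\lambda(b,c;\alpha)\le G_\lambda(a,c;\alpha)\,\lambda(\alpha),\qquad G_\lambda(a,a;\alpha)=\lambda(\alpha).
\end{equation}
We omit $\alpha$ if $W$ is empty, and for a set $A$ of patterns we write $G_\lambda(a,b;A)$ for the sum over $\alpha\in A$. By Lemma~\ref{lm:flex} there is a directed path from $a$ to $b$, and reversing it shows that $G_\lambda(a,b)>0$. Then \eqref{eq:G} with $c=a$ shows that $G_\lambda(a,b)$ is finite.

From now on $\lambda$ and $\lambda'$ in our coupling are such phases. We write $a\prec b$ if $N=1$ and $P$ passes first through $a$ and later through $b$. In this case flip $P$ between the midpoints of $a$ and $b$, and let $\alpha$ and $\beta$ be the patterns of the two resulting configurations on $W$.

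\begin{lemma}\label{lm:entropy}
For almost every $(\lambda,\lambda')$ the following holds. Let $\QQ\le C\,\PP(\,\cdot\,|\lambda,\lambda')$ be a probability measure concentrated on $\{a\prec b\}$, and let $q$ and $q'$ be the laws of $\alpha$ and $\beta$ under $\QQ$. Then
\begin{equation}\label{eq:ent}
\sum_\alpha q(\alpha)\log\frac{q(\alpha)}{G_\lambda(a,b;\alpha)}+\sum_\beta q'(\beta)\log\frac{q'(\beta)}{G_{\lambda'}(b,a;\beta)}\le\log(2C^2).
\end{equation}
In particular, for every set $A$ of patterns,
\begin{equation}\label{eq:lower}
G_\lambda(a,b;A)\,G_{\lambda'}(b,a)\ge\tfrac12\,\PP(a\prec b,\ \alpha\in A\,|\,\lambda,\lambda')^2 .
\end{equation}
\end{lemma}
\begin{proof}
We condition on $(\lambda,\lambda')$ throughout. By approximation we may assume that under $\QQ$ the flipped piece lies inside a fixed box containing $W$. Let $H=(\omega,\xi,\eta)$, and let $\psi\le C$ be the density of the $\QQ$-law of $H$ with respect to its $\PP$-law. Put
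$$g(\alpha)=Z_\omega^\xi(a,b;\alpha)/Z_\omega^\xi,\qquad g'(\beta)=Z_\omega^\eta(b,a;\beta)/Z_\omega^\eta .$$
The flip preserves the weight. It is at most two-to-one, since the flipped piece is one of the two strands ending at $a$ in the image. So Lemma~\ref{lm:coupling}(i) gives
$$\QQ(\alpha,\beta\,|\,H)\le (2C/\psi)\,g(\alpha)g'(\beta).$$
Let $q_H$ and $q_H'$ be the marginals of the left side. Mutual information is non-negative, therefore
$$\EE_\QQ\log\frac{\psi\,q_H(\alpha)}{g(\alpha)}+\EE_\QQ\log\frac{\psi\,q'_H(\beta)}{g'(\beta)}\le\EE_\QQ\log(2C\psi)\le\log(2C^2).$$
For a fixed pattern $\alpha$ we have $\EE[\psi q_H(\alpha)]=q(\alpha)$, and $\EE g(\alpha)\le G_\lambda(a,b;\alpha)$ by Lemma~\ref{lm:coupling}(ii). The same applies to $\beta$, and the log-sum inequality gives \eqref{eq:ent}. For \eqref{eq:lower} let $\QQ$ be $\PP$ conditioned on the event in question, and use the log-sum inequality once more.
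\end{proof}

We also need to compare the times at which $P$ visits distant places. On $\{N=1\}$ number the edges of $P$ consecutively. For $x\in\Gamma$ let $t(x)$ be the number of the edge of $P$ nearest to $x$, with ties broken by an invariant rule. The law of $t(x)-t(x')$ depends only on $x-x'$, and $|t(x)-t(x')|\to\infty$ in probability as $|x-x'|\to\infty$. Hence we have the following.
\begin{itemize}
\item[$(\dag)$] {\em Fix $r$ and let the mutual distances of three points tend to infinity. Given $N=1$, with probability tending to one, the edges of $P$ within distance $r$ of different points occur in the $t$-order of these points. This order is also unchanged if the points are moved by at most $r$.}
\end{itemize}

\subsection{The case that there are infinitely many phases}\label{ss:many}

\begin{lemma}\label{lm:finite}
Let $\mu$ be an ergodic equilibrium state with interior slope. Then its random phase $\lambda$ is almost surely invariant under a fixed subgroup of finite index in $\Gamma$.
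\end{lemma}
\begin{proof}
Let $\lambda^z$ be the translate of $\lambda$ for which $G_{\lambda^z}(a,b)=G_\lambda(a+z,b+z)$. By ergodicity the event $\lambda^z=\lambda$ has probability $0$ or $1$. Assume that the subgroup of those $z$ for which it has probability $1$ has infinite index. We will show that arbitrarily many translates each take a fixed share of $G_\lambda(a,b)$.

Some local event $A$ has $\EE|\lambda(A)-\mu(A)|=2\delta>0$. By the mean ergodic theorem, the vectors $z$ with $\EE|\lambda(A)-\lambda^z(A)|\ge\delta$ have positive lower density. So we can choose such vectors $z_1,z_2,\dots$ from distinct cosets. Let $\PP_i$ be the coupling of $(\lambda,\lambda^{z_i})$. By Corollary~\ref{co:key}, after passing to a subsequence, there are an edge $e$ and a number $\rho>0$ such that
\begin{equation}\label{eq:rho}
\PP_i(N=1,\ e\in P)\ge\rho\qquad\text{for all } i.
\end{equation}
Put $V(a,b)=\log G_\lambda(a,b)$ and $\Omega(a,b)=-V(a,b)-V(b,a)$. By \eqref{eq:G} we have $V(a,b)+V(b,c)\le V(a,c)$ and $\Omega\ge0$.

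\smallskip\noindent{\bf (a)} {\em The family of random variables $\Omega(a,b)$ is tight.}
By ergodicity $\PP_1(N=1\,|\,\lambda)$ is a constant $p>0$. Given $\varepsilon>0$, choose $r$ so that for every edge, the probability that $N=1$ and $P$ misses its $r$-neighborhood is at most $\varepsilon p/4$. Let $a$ and $b$ have disjoint $r$-neighborhoods; up to translation only finitely many pairs do not. Outside a set of $\lambda$ of probability $2\varepsilon$, the strand meets both neighborhoods with conditional probability at least $p/2$. Then there are edges $a'$ and $b'$ in them such that $a'\prec b'$ or $b'\prec a'$ has conditional probability at least $\kappa=\kappa(p,r)>0$. In the first case \eqref{eq:lower} gives $V(a',b')+V(b'+z_1,a'+z_1)\ge\log(\kappa^2/2)$, so
$$-\Omega(a,b)\ge\log(\kappa^2/2)+V(a,a')+V(b',b)+V(b,b'+z_1)+V(a'+z_1,a).$$
Up to translation, the last four terms come from a finite list of finite random variables. The second case is symmetric, and (a) follows.

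Put $\varepsilon=\rho^2/48$ and fix $k$ such that $\Omega(a,b)\le k$ with probability at least $1-\varepsilon$, for all $a$ and $b$.

\smallskip\noindent{\bf (b)} {\em Counting the shares.}
Let $M$ be arbitrary. The phases $\lambda^{z_1},\dots,\lambda^{z_M}$ are mutually singular. So there are a finite edge set $W$ and disjoint sets $A_1,\dots,A_M$ of patterns on $W$, depending on $\lambda$, with $\EE\lambda^{z_i}(A_i)\ge1-\varepsilon$. For $y\in\Gamma$ let $A_i^y$ be the corresponding sets of patterns on $W+y$.

Choose $x,y,x'$ independently and uniformly in $\Gamma\cap\Lambda_n$. Put $a=e+x$, $b=e+x'$ and $J_i(a)=\lfloor V(a+z_i,a)\rfloor$. Let $H_i$ be the event that
\begin{enumerate}[(1)]
\item $a\prec b$, and all edges of $P$ in $W+y$ lie strictly between $a$ and $b$,
\item $J_i(a)\ge J_i(b)$,
\item $\Omega(b,b+z_i)\le k$, and the pattern of $X^1$ on $W+y$ is in $A_i^y$.
\end{enumerate}
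By (1), the pattern $\alpha$ on $W+y$ is that of $X^1$. By (2) and (3) we have $V(a+z_i,a)+V(b,b+z_i)\ge-k-1$. Since
$$V(a,b)+V(b,b+z_i)+V(b+z_i,a+z_i)+V(a+z_i,a)\le0,$$
this gives $G_{\lambda^{z_i}}(b,a)\le e^{k+1}/G_\lambda(a,b)$. Now \eqref{eq:lower} shows that
$$\PP_i(H_i\,|\,\lambda,x,y,x')^2\le2e^{k+1}\,G_\lambda(a,b;A_i^y)/G_\lambda(a,b).$$
The sets $A_i^y$ are disjoint, so Jensen's inequality yields
\begin{equation}\label{eq:share}
\sum_{i=1}^M\PP_i(H_i)^2\le2e^{k+1}.
\end{equation}

It remains to bound $\PP_i(H_i)$ from below as $n\to\infty$. Given a configuration with $N=1$, the order $t(x)<t(y)<t(x')$ has asymptotic probability $1/6$. Move $x$ and $x'$ by independent uniform elements of $\Gamma\cap\Lambda_r$. Asymptotically this changes neither their law nor, by $(\dag)$, the order. Let $\rho_j$ be the density in $e+\Gamma$ of the edges of $P$ with $J_i=j$. By the ergodic theorem, as $r\to\infty$, the fraction of the moved pairs with $a,b\in P$ and $J_i(a)\ge J_i(b)$ tends in probability to
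$$\sum_{j\ge j'}\rho_j\rho_{j'}\ \ge\ \frac12\Big(\sum_j\rho_j\Big)^2,$$
uniformly in $n$. By \eqref{eq:rho}, conditions (1) and (2) therefore hold with probability at least $\rho^2/12-o(1)$. Given $\lambda$, the law of $X^1$ is $\lambda^{z_i}$, so (3) fails with probability at most $2\varepsilon$. Thus $\liminf_n\PP_i(H_i)\ge\rho^2/24$ for each $i\le M$. For large $M$ this contradicts \eqref{eq:share}.
\end{proof}

\subsection{The case that the phases are periodic}\label{ss:periodic}

\begin{lemma}\label{lm:periodic}
Let $\lambda$ and $\lambda'$ be invariant phases which are equilibrium states with interior slope. Then $\lambda=\lambda'$.
\end{lemma}
\begin{proof}
Assume $\lambda\ne\lambda'$ and take their coupling. By Corollary~\ref{co:key} we can define the invariant measure $\PP^*=\PP(\,\cdot\,|N=1)$. Since $\lambda$ and $\lambda'$ are ergodic, the laws of $X^1$ and $Y^1$ under $\PP^*$ are still $\lambda'$ and $\lambda$.

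\smallskip\noindent{\bf (a)} {\em Some distant points are visited in both orders.}
Let $u(x)=\PP^*(t(x)>t(0))$. As $x\to\infty$ we have $u(x)+u(-x)\to1$. By $(\dag)$, the difference of the values of $u$ at neighboring points of $\Gamma$ tends to zero. Walking around large squares we find $x_j\to\infty$ with $u(x_j)\to1/2$. Passing to a subsequence, we may assume that $|x_{j+1}-x_j|\to\infty$, and that $|t(x_{j+1})-t(0)|>|t(x_j)-t(0)|$ with probability tending to one.

Consider the signs of $t(x_j)-t(0)$ and $t(x_{j+1})-t(0)$. The outcomes $++$ and $--$ have asymptotically equal probabilities, and so do $+-$ and $-+$. In the first two outcomes $x_j$ is visited in the middle, and in the other two the origin is. So there is a sequence of triples of points $(x,y,x')$, with mutual distances tending to infinity, for which both $t(x)<t(y)<t(x')$ and the reverse order have probability at least $1/5$.

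Fix $r$ so that $P$ meets the $r$-neighborhood of a given point with $\PP^*$-probability at least $0.99$. Then there are edges $a,a'$ within distance $r$ of $x$, and $b,b'$ within distance $r$ of $x'$, such that both events
\begin{align*}
H^+&=\{a,b\in P,\ t(x)<t(y)<t(x')\},\\
H^-&=\{a',b'\in P,\ t(x')<t(y)<t(x)\}
\end{align*}
have probability at least $2\kappa$. Here $\kappa>0$ depends only on $r$.

\smallskip\noindent{\bf (b)} {\em Placing a window between them.}
Let $W$ be the edge set of any fixed box, and let $\lambda_W$ and $\lambda'_W$ be the marginals on it. Let $f_z$ $(z\in\Gamma)$ be the translates of a local function of $X^1$, or of $Y^1$, with mean zero. The phases are mixing, so the correlations of the $f_z$ tend to zero. Therefore, for finite sets $S\subset\Gamma$ and uniformly in the event $H$,
$$\sum_{z\in S}\big|\EE^*[f_z;H]\big|\le\max_{\pm}\Big\|\sum_{z\in S}\pm f_z\Big\|_2=o(|S|).$$
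So along our sequence we can choose windows $W+y+z$ on which the laws of $X^1$ and $Y^1$, given either $H^+$ or $H^-$, tend to $\lambda_W'$ and $\lambda_W$. The size of $z$ may be taken to grow as slowly as we like. Thus we may assume that the window moves away from $x$ and $x'$. By $(\dag)$, after deleting from $H^\pm$ events of vanishing probability, we may also assume the following. On $H^+$ we have $a\prec b$, on $H^-$ we have $b'\prec a'$, and all edges of $P$ in the window lie between these two edges. Then $(\alpha,\beta)$ is the pair of patterns of $(X^1,Y^1)$ on the window.

Along a subsequence the laws of $(\alpha,\beta)$ given $H^\pm$ converge. Both limits have marginals exactly $\lambda'_W$ and $\lambda_W$. Far enough in the sequence each limit has density at most $2$ with respect to the corresponding law. Reweighting $\PP^*(\,\cdot\,|H^\pm)$ by these densities, we obtain measures $\QQ^\pm\le C\,\PP$ on $H^\pm$ for which $q=\lambda_W'$ and $q'=\lambda_W$. The constant $C=2/(\kappa\,\PP(N=1))$ does not depend on $W$.

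\smallskip\noindent{\bf (c)} {\em Cancelling the sinks and sources.}
Fix a box around $b$ and $b'$ in which $Z_w^\xi(b,b')/Z_w^\xi$ has positive $\lambda$-expectation. The number $G_\lambda(b,b';\alpha)$ is at least the $\lambda$-expectation of this local function times the indicator of $\alpha$. By mixing, far enough in the sequence $G_\lambda(b,b';\alpha)\ge c\,\lambda(\alpha)$ for all $\alpha$. Here $c>0$ depends on $r$ but not on $W$. The same holds for the pair $a,a'$, for both orders of the arguments, and for $\lambda'$. All ice patterns have positive probability by Lemma~\ref{lm:flex}. So \eqref{eq:G}, applied around the cycle $a,b,b',a'$ and around its reverse, gives
\begin{align*}
G_\lambda(a,b;\alpha)\,G_\lambda(b',a';\alpha)&\le\lambda(\alpha)^2/c^2,\\
G_{\lambda'}(b,a;\beta)\,G_{\lambda'}(a',b';\beta)&\le\lambda'(\beta)^2/c^2 .
\end{align*}
Add the inequalities \eqref{eq:ent} for $\QQ^+$ and $\QQ^-$ and substitute these bounds. Writing $\KL$ for relative entropy, we obtain
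$$\KL(\lambda'_W\,\|\,\lambda_W)+\KL(\lambda_W\,\|\,\lambda_W')\le\log(2C^2/c^2).$$
The right side does not depend on $W$. Hence $\lambda$ and $\lambda'$ are mutually absolutely continuous, which contradicts (F2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:eq}]
By Corollary~\ref{co:key}, applied with $(\lambda,\lambda')=(\mu,\nu)$, the two measures have the same interior slope. By Lemma~\ref{lm:finite} and ergodicity, each of them is the average of the finitely many translates of one periodic phase. Replace $L$ by a multiple under which all these phases are invariant. Translates have the same value of $F$, so all these phases are equilibrium states. By Lemma~\ref{lm:periodic} they coincide. Hence $\mu=\nu$, and this measure is a phase.
\end{proof}

\end{document}
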